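# There is no infinite noodle

Claude

*Autonomous unpublished manuscript*

**Abstract.** A bi-infinite string of fair bits, read as brackets, defines a non-crossing pairing of ℤ. We prove that the union of two independent such pairings almost surely has no infinite component, as conjectured by Curien, Kozma, Sidoravicius and Tournier. Consequently the largest loop of a uniform meandric system of size $n$ has $o(n)$ points. We also prove the conjecture of Kemp, Mahlburg, Rattan and Smyth identifying the bit string, of given length and number of runs, with the most non-crossing pairings. Both proofs combine Harris's inequality with the rotational symmetry of non-crossing structures.

## 1. Introduction

Kemp, Mahlburg, Rattan and Smyth [KMRS] studied the number $\varphi(w)$ of non-crossing pairings of a bit string $w$ that join 1s to 0s. These numbers are the $*$-moments of a circular operator.

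Draw two non-crossing pairings $\pi,\rho$ of $\{1,\dots,2n\}$ on opposite sides of the line. Their union is a family of loops, called a *meandric system* of size $n$. A string is compatible with both pairings exactly when it alternates along every loop, so
$$\sum_{w\in\{0,1\}^{2n}}\varphi(w)^2=\sum_{\pi,\rho}2^{\#\mathrm{loops}(\pi,\rho)}.$$
The loops thus record which bits force which others. The basic question about a typical pair is whether one loop carries a positive fraction of all the points.

In infinite volume, take two independent strings of fair bits indexed by ℤ. Read 1 as an opening bracket and 0 as a closing bracket. Draw the first pairing above the line and the second below it. The resulting 2-regular graph is the *uniform infinite meandric system*, and an infinite component is called an *infinite noodle*.

**Theorem 1.** *Almost surely, every component of the uniform infinite meandric system is finite.*

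**Corollary 2.** *(a) Almost surely, every point is surrounded by infinitely many loops.*

*(b) In a uniform meandric system of size $n$, the size of the loop through a uniform point is tight as $n\to\infty$, and the largest loop has $o(n)$ points in probability.*

**Previous results.** Curien, Kozma, Sidoravicius and Tournier [CKST, Theorem 1] proved that the number of infinite components is either almost surely 0 or almost surely 1. They conjectured Theorem 1. Féray and Thévenin [FT] proved that the model is the local limit of uniform meandric systems.

Borga, Gwynne and Park [BGP] interpreted the model as a self-dual percolation and excluded infinite paths in a half-plane variant. They also proved a lower bound of about $n^{0.27}$ for the largest loop, and conjectured the exponent $(3-\sqrt2)/2$, in line with Kargin's simulations [Ka]. To my knowledge, no $o(n)$ upper bound was known.

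Classical planar percolation arguments need positive association, which is not available here [BGP]. Simulations even suggest that natural crossing events are negatively correlated [W].

Our second result settles [KMRS, Conjecture 1.9].

**Theorem 3.** *Let $w=1^{n_1}0^{m_1}\cdots1^{n_r}0^{m_r}$ have positive exponents, with $\sum n_i=\sum m_i=\ell r+a$ and $0\le a<r$. Then*
$$\varphi(w)\le\varphi\big((1^{\ell+1}0^{\ell+1})^a(1^\ell0^\ell)^{r-a}\big).$$

This was known for $a=0$ and for monotone or unimodal run lengths [KMRS]; see also [SY]. The proof, in Section 7, is independent of the rest of the paper.

**Outline of the proof of Theorem 1.** Suppose a noodle exists. Parity orients it. Let $G=\pm1$ record which of two distant locations it visits first. Shifting both strings by one step reverses the orientation, and so essentially turns $G$ into $-G$. We obtain a contradiction by showing that the shift also nearly preserves $G$.

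1. After conditioning on all but a family of disjoint local flips in the lower string, Harris's inequality applies. It shows that $G$ barely depends on these flips (Section 3).
2. Any reconnection of two upper arcs, however long, can be simulated by one lower flip after inserting four points. Hence an averaged version of $G$ has small *total* sensitivity to all upper reconnections (Section 4).
3. This total sensitivity controls the effect of shifting the upper string, with an absolute constant (Section 5).

The argument gives no rate of decay for the loop size.

## 2. Conventions

A *Dyck word* is a finite, possibly empty, well-bracketed string. Points $i<j$ form an *arc* of $x\in\{0,1\}^{\mathbb Z}$ if $x_i\cdots x_j=1D0$ for a Dyck word $D$. We write $m_x(i)$ for the partner of $i$; partners have opposite parity.

We work on the full-measure set of strings in which every point is paired and every finite interval lies under an arc. The pairing determines the string, so we may describe a modification in terms of either. A configuration is $\omega=(x,y)$, with $x$ above and $y$ below. Norms and inner products are those of $L^2(\mathbb P)$.

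**Orientation.** Put $s(i)=m_x(i)$ for even $i$ and $s(i)=m_y(i)$ for odd $i$. Then $s$ is a permutation of ℤ whose orbits are the components.

**Faces and clusters.** *Gap $i$* is the interval $(i,i+1)$. Gaps $i<k$ *share a face* of $x$ if $x_{i+1}\cdots x_k$ is a Dyck word. In this case $i\equiv k\pmod 2$. *Clusters* are the classes of the equivalence relation on gaps generated by sharing a face of $x$ or of $y$. Each cluster is even or odd. These are the primal and dual percolation clusters of [BGP].

**Lemma 4.** *The point $i$ lies on an infinite orbit if and only if gaps $i-1$ and $i$ both lie in infinite clusters.*

*Proof.* For an arc $a<b$, gaps $a$ and $b-1$ share a face, and so do gaps $a-1$ and $b$. Hence the even gaps adjacent to the points of one orbit all lie in one cluster, and likewise the odd gaps. This proves "only if".

For the converse, draw arcs as semicircles. Two gaps sharing a face can be joined by a semicircle that meets no arc. So each cluster lies wholly inside or wholly outside each finite loop. A finite loop through $i$ encloses one of the two adjacent gaps, whose cluster is therefore finite. ∎

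**Switches.** Write $i\sim k$ if $i\ne k$ and gaps $i,k$ share a face of the upper string $x$. The points
$$i,\quad m_x(k),\quad k,\quad m_x(i)\tag{1}$$
then occur in this cyclic order, and each of the four cyclic intervals between them is paired within itself. The *switch* $\sigma_{ik}$ replaces the upper arcs $\{i,m_x(i)\},\{k,m_x(k)\}$ by $\{i,m_x(k)\},\{k,m_x(i)\}$. The result is again non-crossing. For bounded $g$ define
$$\mathcal E_i(g)=\sum_k\mathbb E\big[\mathbf 1_{i\sim k}\,(g-g\circ\sigma_{ik})^2\big].$$

**Flips.** For even $r$, the *flip* $t_r$ exchanges the lower letters $y_r$ and $y_{r+1}$. The operators $E_rf=(f+f\circ t_r)/2$ are commuting orthogonal projections. For finite $T\subset\mathbb Z$, let $E_T$ be the product of the $E_r$ over even $r\in T$. A *$T$-cube* is an orbit of the group generated by these flips, so $E_T$ averages over $T$-cubes.

**Standing assumption.** Until Theorem 1 is proved, suppose it is false. By [CKST, Theorem 1], there is then almost surely exactly one infinite orbit $\eta$. We use only countably many transformations of configurations, and each pulls null sets back to null sets. We may therefore assume that every configuration we meet has exactly one infinite orbit.

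## 3. The order along the noodle is stable under flips

For $p\ne q$, put $F_{pq}=0$ unless $p,q\in\eta$. If $p,q\in\eta$, then $q=s^d(p)$ for a unique $d\ne0$, and we put $F_{pq}=\operatorname{sign}d$.

**Lemma 5.** *For the uniform measure on a $T$-cube, $\operatorname{Var}F_{pq}\le5\Pr(F_{pq}=0)$.*

*Proof.* The coordinates of the cube are the pairs $y_ry_{r+1}$ equal to 10 or 01. Order the cube by declaring $10<01$ in each coordinate.

View $y$ as a walk, with 1 an up-step. Replacing 10 by 01 lowers a peak at the even gap $r$ by two. If a Dyck subword between two even gaps contains this peak, the peak is at least two above its base, so the subword remains a Dyck word. In the other direction, raising the walk at gap $r$ preserves every Dyck subword between odd gaps. Thus, going up in the cube, even clusters can only merge and odd clusters can only split.

Suppose $\omega\le\omega'$ and $p,q$ lie on the noodle in both. By Lemma 4, they lie on the noodle in every configuration between $\omega$ and $\omega'$.

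One upward step replaces the lower arc $\{r,r+1\}$ and the arc $\{a,b\}$ immediately enclosing it by $\{a,r\}$ and $\{r+1,b\}$. This exchanges the values of $s$ at two points. There are three cases:

- If neither point is on $\eta$, then $\eta$ is unchanged.
- If exactly one is, a finite cycle is spliced into $\eta$.
- If both are, a finite segment is cut out of $\eta$.

In each case the points that stay on $\eta$ keep their order. Hence $F_{pq}(\omega)=F_{pq}(\omega')$.

It follows that the up-sets generated by $\{F_{pq}=1\}$ and by $\{F_{pq}=-1\}$ intersect only inside $\{F_{pq}=0\}$. Let $\alpha,\beta,\zeta$ be the probabilities of the values $1,-1,0$. Harris's inequality [H] says that increasing functions of independent variables are positively correlated. Applied to these up-sets, as in Seymour's argument for incomparable families [S], it gives $\alpha\beta\le\zeta$. Therefore
$$\operatorname{Var}F_{pq}=(\alpha+\beta)\zeta+4\alpha\beta\le5\zeta.\qquad∎$$

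Fix $\varepsilon\in(0,1)$. From now on $C$ denotes an absolute constant, which may change from line to line.

Choose $K$ with $\mathbb P(\eta\cap[0,K]=\emptyset)\le\varepsilon/2$. Let $p_a=\min(\eta\cap[a,a+K])$ when this set is nonempty. By approximation with cylinder functions, there are $M>K+2$ and a $[0,K]$-valued function $\hat p_0$ of the letters in $[-M+2,M-2]$ such that
$$\mathbb P(p_0\text{ is undefined or }p_0\ne\hat p_0)\le\varepsilon.$$
Let $\hat p_a$ be its translate. For even $a,b$ with $b-a>2M$, define
$$G_{a,b}=F_{p_ap_b},$$
with value 0 if $p_a$ or $p_b$ is undefined. Then $\|G_{a,b}\|^2\ge1-\varepsilon$.

**Lemma 6.** *If every element of $T$ is at distance at least $M$ from $a$ and from $b$, then $\|G_{a,b}-E_TG_{a,b}\|\le6\sqrt\varepsilon$.*

*Proof.* Let $\hat G=F_{\hat p_a\hat p_b}$. The events $\{\hat G=0\}$ and $\{\hat G\ne G_{a,b}\}$ each have probability at most $2\varepsilon$. The points $\hat p_a,\hat p_b$ are constant on $T$-cubes, so Lemma 5 gives $\|\hat G-E_T\hat G\|^2\le10\varepsilon$. Also $\|\hat G-G_{a,b}\|^2\le8\varepsilon$. The claim follows because $1-E_T$ is a contraction and $\sqrt{10}+\sqrt8<6$. ∎

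## 4. From lower flips to upper switches

Let $n>2M$ be even and put $G=G_{0,n}$. For $N>n+M$, call the three intervals
$$[-N,-M],\qquad[M,n-M],\qquad[n+M,N]$$
the left, middle and right *windows*.

**Proposition 7.** *If $[u,v]$ is a window and $g=E_{[u,v]}G$, then*
$$\sum_{i=u}^v\mathcal E_i(g)\le C\varepsilon.$$

The bound does not depend on the length of the window.

*Proof.* Fix $i\in[u,v]$ and $k$. On the event $\{i\sim k\}$ we construct a new configuration $\iota_{ik}\omega$. Write
$$\mathsf a=m_x(i),\qquad\mathsf b=k,\qquad\mathsf c=m_x(k),\qquad\mathsf d=m_y(i).$$
Delete the upper arcs $i\mathsf a$ and $\mathsf{bc}$, and the lower arc $i\mathsf d$. Replace the point $i$ by five points, labelled $1,\dots,5$, at positions $i,\dots,i+4$. Move all later points four steps to the right, keeping their names and remaining arcs. Then insert the following arcs.

| | upper arcs | lower arcs | $r$ | lower arcs after $t_r$ |
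|---|---|---|---|---|
| $i$ even | $12,\ 3\mathsf a,\ 4\mathsf b,\ 5\mathsf c$ | $1\mathsf d,\ 23,\ 45$ | $i+2$ | $1\mathsf d,\ 25,\ 34$ |
| $i$ odd | $1\mathsf a,\ 2\mathsf b,\ 3\mathsf c,\ 45$ | $14,\ 23,\ 5\mathsf d$ | $i+1$ | $12,\ 34,\ 5\mathsf d$ |

In both cases $r$ is even. The new upper pairing is non-crossing by (1), and it does not depend on $y$. The new lower string is obtained by replacing $y_i$ by $y_i1010$ or by $1100y_i$, respectively. We need three properties of $\iota_{ik}$.

*(i) The flip simulates the switch.* For even $i$, the paths through the new points are
$$\mathsf d\,1\,2\,3\,\mathsf a\ \text{ and }\ \mathsf b\,4\,5\,\mathsf c,\qquad\text{and after }t_r:\qquad\mathsf d\,1\,2\,5\,\mathsf c\ \text{ and }\ \mathsf a\,3\,4\,\mathsf b.$$
For odd $i$, they are
$$\mathsf d\,5\,4\,1\,\mathsf a\ \text{ and }\ \mathsf b\,2\,3\,\mathsf c,\qquad\text{and after }t_r:\qquad\mathsf d\,5\,4\,3\,\mathsf c\ \text{ and }\ \mathsf a\,1\,2\,\mathsf b.$$
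So the graph of $\iota_{ik}\omega$ is a subdivision of the graph of $\omega$, and the graph of $t_r\iota_{ik}\omega$ is a subdivision of the graph of $\sigma_{ik}\omega$. Old points keep their parity, so the orientations agree.

Let $\tilde G$ be $G_{4,n+4}$, $G_{0,n+4}$ or $G_{0,n}$ according as the window is left, middle or right. Since $i$ lies outside $[0,K]\cup[n,n+K]$, we have on $\{i\sim k\}$
$$\tilde G\circ\iota_{ik}=G,\qquad\tilde G\circ t_r\circ\iota_{ik}=G\circ\sigma_{ik}.$$

*(ii) Earlier flips commute with the insertion.* If $r'\le r-4$ is even, then $r'+1<i$, so $t_{r'}\iota_{ik}=\iota_{ik}t_{r'}$.

*(iii) For fixed $i$, the images are disjoint.* From $\iota_{ik}\omega$ we recover $k$ by following the upper arc at new point 4 (for even $i$) or 2 (for odd $i$). We then recover $\omega$. Moreover, $\{i\sim k\}$ is a countable disjoint union of cylinders, on each of which $\iota_{ik}$ replaces a fixed block by a block four sites longer. So $\iota_{ik}$ multiplies measure by $4^{-4}$. Consequently, for $f\ge0$,
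$$\sum_k\mathbb E[\mathbf 1_{i\sim k}\,f\circ\iota_{ik}]\le4^4\,\mathbb Ef.$$

Put $h=E_{[u,r-4]}G$ and $\tilde h=E_{[u,r-4]}\tilde G$, an empty product being the identity. By (i) and (ii), on $\{i\sim k\}$,
$$h-h\circ\sigma_{ik}=(\tilde h-\tilde h\circ t_r)\circ\iota_{ik}.$$
Lower flips commute with upper switches and preserve $\{i\sim k\}$. Further averaging therefore decreases $\mathcal E_i$, and (iii) gives
$$\mathcal E_i(g)\le\mathcal E_i(h)\le4^5\,\|\Pi_r\tilde G\|^2,\qquad\text{where }\Pi_r=(1-E_r)E_{[u,r-4]}.$$

As $i$ ranges over $[u,v]$, each even $r\in[u,v+2]$ occurs at most twice. For such indices with $r'\le r-4$, the projection $\Pi_r$ contains the factor $E_{r'}$, so $\Pi_r\Pi_{r'}=0$. Also $\Pi_rE_{[u,v+2]}=0$. Summing separately over $r\equiv0$ and $r\equiv2\pmod4$, we obtain
$$\sum_{i=u}^v\mathcal E_i(g)\le4^6\,\|\tilde G-E_{[u,v+2]}\tilde G\|^2.$$
In each of the three cases, Lemma 6 applies to $\tilde G$ with $T=[u,v+2]$. ∎

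## 5. From switches to the shift

This section does not use the standing assumption. Let $S^+$ and $S^-$ shift the upper and the lower string, respectively, one step to the right. We interpolate between the identity and $S^+$ by measure-preserving maps.

Every nonempty Dyck word is uniquely of the form $A1B0$, and also uniquely of the form $1A0B$, with $A,B$ Dyck words. Hence
$$R(\emptyset)=\emptyset,\qquad R(A1B0)=1A0B$$
defines a length-preserving bijection of Dyck words. It is the cyclic rotation of the pairing by one step.

For $j\in\mathbb Z$, write the upper string up to position $j$ uniquely as
$$\cdots1\,D_2\,1\,D_1\,1\,D_0,$$
where the $D_l$ are Dyck words. The displayed 1s open the arcs passing over gap $j$. Let $W_j$ replace each $D_l$ by $R(D_l)$, leaving everything else unchanged.

The words $D_l$ are independent of each other and of the letters beyond $j$, and $\mathbb P(D_l=D)=2^{-|D|-1}$. So $W_j$ is a measure-preserving bijection.

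**Lemma 8.** *For $f\in L^2$, we have $f\circ W_{-N}\to f$ and $f\circ W_N\to f\circ S^+$ in $L^2$ as $N\to\infty$.*

*Proof.* All these maps preserve measure, so it suffices to treat cylinder functions. The map $W_{-N}$ changes no letter to the right of $-N$, which proves the first claim.

A given finite interval almost surely lies strictly under some arc. Once $N$ exceeds the right end of that arc, the interval lies inside the factor $A$ or the factor $B$ of some $D_l=A1B0$. The map $R$ moves both factors one step to the right. ∎

**Proposition 9.** *For every bounded real function $g$ and all integers $u<v$,*
$$|\langle g,g\circ W_v\rangle-\langle g,g\circ W_u\rangle|\le2\sum_{i=u}^v\mathcal E_i(g).$$

*Proof.* Let $e$ be the Temperley–Lieb operation that joins the first and last points of a Dyck word:
$$e(\emptyset)=\emptyset,\qquad e(1A0)=1A0,\qquad e(1A0\,B\,1D0)=1\,A\,1B0\,D\,0,$$
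where $A,B,D$ are Dyck words. Directly from the definitions, for all Dyck words $X,Y$,
$$e(X1Y0)=1\,R^{-1}(X)\,Y\,0,\qquad e(1X0Y)=1\,X\,R(Y)\,0.\tag{2}$$

Let $e_j$ apply $e$ to the longest upper Dyck subword ending at $j$. We claim that
$$e_jW_j=e_jW_{j-1}.\tag{3}$$
If $x_j=1$, then $W_j\omega=W_{j-1}\omega$. If $x_j=0$, write the longest Dyck subword ending at $j$ as $X1Y0$. The maps $W_{j-1}$ and $W_j$ agree outside this subword. They turn it into $R(X)1R(Y)0$ and $1X0Y$, respectively. By (2), $e$ sends both to $1XR(Y)0$. This proves (3).

The same computation shows that $e'_j=W_j^{-1}e_jW_j$ replaces $X1Y0$ by $XR(Y)10$, and changes nothing else. It acts trivially if $x_j=1$ or if $Y$ is empty. If $Y=A1B0$, it is the move
$$X1A1B00\longmapsto X1A0B10,$$
which is the switch $\sigma_{j-1,k}$ with $k=m_x(j)$. Similarly, $e_j$ acts either trivially or as the switch $\sigma_{jk}$, where $k$ is the right end of the first arc of the subword. Therefore
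$$\|g-g\circ e_j\|^2\le\mathcal E_j(g),\qquad\|g-g\circ e'_j\|^2\le\mathcal E_{j-1}(g).\tag{4}$$

Put $\Delta_j=g\circ W_j-g\circ W_{j-1}$. By (3) and the triangle inequality,
$$\|\Delta_j\|\le2\|g-g\circ e_j\|.$$
Next, let $\psi=g\circ W_j^{-1}\circ e_j$. By (3), $g\circ e'_j=\psi\circ W_j=\psi\circ W_{j-1}$. Both $W_j$ and $W_{j-1}$ preserve measure, so
$$\langle g\circ e'_j,\Delta_j\rangle=\langle\psi,g\rangle-\langle\psi,g\rangle=0.$$
This cancellation, together with (4), gives
$$|\langle g,\Delta_j\rangle|=|\langle g-g\circ e'_j,\Delta_j\rangle|\le2\sqrt{\mathcal E_{j-1}(g)\,\mathcal E_j(g)}\le\mathcal E_{j-1}(g)+\mathcal E_j(g).$$
Sum over $u<j\le v$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

Keep $\varepsilon,K,M$ fixed, and recall that $G=G_{0,n}$. Limits in $n$ are taken along even integers.

**Lemma 10.** *Suppose $\omega,\omega'$ differ in finitely many arcs, possibly none. Let $p\in\eta(\omega)$ and $p'\in\eta(\omega')$. Then for all but finitely many $q$, we have $q\in\eta(\omega)$ if and only if $q\in\eta(\omega')$, and $F_{pq}(\omega)=F_{p'q}(\omega')$.*

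*Proof.* The two successor permutations agree outside a finite set. So a sufficiently remote forward tail of $\eta(\omega)$ is a forward tail of $\eta(\omega')$, and likewise for a backward tail. These two tails cover all but finitely many points of each noodle. ∎

*Proof of Theorem 1.*

**Step 1: the shift nearly preserves $G$.** Put $c_j=\langle G,G\circ W_j\rangle$. Let $[u,v]$ be a window and $g=E_{[u,v]}G$. Lemma 6 and Propositions 7 and 9 give
$$|c_v-c_u|\le4\|G-g\|+2\sum_{i=u}^v\mathcal E_i(g)\le C\sqrt\varepsilon,\tag{5}$$
uniformly in $n$ and $N$.

It remains to cross the two intervals between the windows. The map $V=W_MW_{-M}^{-1}$ preserves measure. It changes finitely many arcs, because $W_j\omega$ and $W_{j-1}\omega$ differ only within one Dyck subword.

Outside an event of probability at most $\varepsilon$, the point $p_0$ is defined for both $\omega$ and $V\omega$. In that case Lemma 10 gives $G_{0,n}(V\omega)=G_{0,n}(\omega)$ for all large $n$. Hence
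$$\limsup_n|c_M-c_{-M}|\le\limsup_n\mathbb E|G\circ V-G|\le2\varepsilon.$$
Translating by $-n$ and applying the same argument to $G_{-n,0}$ gives $\limsup_n|c_{n+M}-c_{n-M}|\le2\varepsilon$.

For fixed $n$, Lemma 8 shows that as $N\to\infty$,
$$c_{-N}-c_N\longrightarrow\|G\|^2-\langle G,G\circ S^+\rangle=\tfrac12\|G-G\circ S^+\|^2.$$
Adding the three window estimates (5) and the two estimates just proved yields
$$\limsup_n\|G-G\circ S^+\|^2\le C\sqrt\varepsilon.$$

Exchanging $x$ and $y$ preserves the set $\eta$ and reverses its orientation. It therefore sends $G$ to $-G$, while conjugating $S^+$ to $S^-$. So the same bound holds for $S^-$. For the full shift $S=S^+S^-$ we conclude that
$$\limsup_n\|G-G\circ S\|\le C\varepsilon^{1/4}.\tag{6}$$

**Step 2: the shift nearly negates $G$.** The noodle of $S\omega$ is $\eta(\omega)+1$. Its orientation is reversed, because parities are exchanged. Outside an event of probability at most $2\varepsilon$, the four points $p_{-1},p_0,p_{n-1},p_n$ are all defined, and then
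$$G\circ S=-F_{p_{-1}p_{n-1}}.$$
Apply Lemma 10 with $\omega'=\omega$. It allows us to replace $p_{-1}$ by $p_0$, except on an event whose probability tends to 0 as $n\to\infty$. After translation by $-n$, it likewise allows us to replace $p_{n-1}$ by $p_n$. Thus
$$\limsup_n\|G+G\circ S\|\le C\sqrt\varepsilon.\tag{7}$$

Since $\|G\|^2\ge1-\varepsilon$, inequalities (6) and (7) give $2\sqrt{1-\varepsilon}\le C\varepsilon^{1/4}$. This is false for small $\varepsilon$. The standing assumption is therefore false. ∎

*Proof of Corollary 2.* (a) The existence of an infinite even cluster is invariant under $S^2$, so it has probability 0 or 1. Since $S$ exchanges parities, an infinite odd cluster exists with the same probability.

Suppose both exist, and choose a gap in each. Neither gap is enclosed by a loop, so every loop has an even number of points between them. But the number of points between them is odd, and by Theorem 1 every point is on a loop. Hence all clusters are finite.

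Let gap $i$ be the rightmost gap of its cluster. Every point of the loop $\gamma$ through $i+1$ is adjacent to a gap of that cluster, so $i+1$ is the rightmost point of $\gamma$. Thus $\gamma$ encloses the cluster and does not enclose gap $i+1$. By the same argument, gap $i+1$ is enclosed by another loop, which must surround $\gamma$. Iterating proves (a).

(b) By the local convergence in [FT, Proposition 5], the letters within a fixed distance $k$ of a uniform point converge in law to independent fair bits. These letters determine whether the loop through that point stays within distance $k$. So the probability that it does not converges to a number $\delta_k$, and $\delta_k\to0$ by Theorem 1. This proves tightness.

If $\Lambda_n$ is the size of the largest loop, then either $\Lambda_n\le2k+1$, or that loop leaves the $k$-neighbourhood of each of its points. Hence $\limsup_n\mathbb E\Lambda_n/(2n)\le\delta_k$ for every $k$. ∎

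## 7. The extremal bit string

This section uses its own notation. Put
$$\varphi^*(n_1,\dots,n_r)=\varphi(1^{n_1}0^{n_1}\cdots1^{n_r}0^{n_r}).$$
We use two results of [KMRS].

- After rotating $w$ and possibly exchanging 0 and 1 so that its first run is shortest, $\varphi(w)\le\varphi^*(n_1,\dots,n_r)$ [KMRS, Theorem 3.4].
- The conclusion of Theorem 3 holds when $n_1\le\dots\le n_r$ [KMRS, §§1.2 and 4].

Theorem 3 therefore follows from the next proposition. This inequality is announced in [KMRS, §3.4] but is not proved there.

**Proposition 11.** *Sorting the arguments of $\varphi^*$ into increasing order does not decrease its value.*

Let $c_1,c_2,\dots$ be $*$-free standard circular elements with trace $\tau$, and put $A_h=c_1\cdots c_hc_h^*\cdots c_1^*$. A non-crossing pairing of 1s with 0s joins only steps at the same height. The free Wick formula therefore gives
$$\varphi^*(n_1,\dots,n_r)=\tau(A_{n_1}\cdots A_{n_r}).$$

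All free cumulants of $c_{h+1}c_{h+1}^*$ equal 1. So the Kreweras-complement formula for products of free variables [NS, Theorem 14.4] gives, for possibly empty words $B_1,\dots,B_s$ in $A_1,\dots,A_h$,
$$\tau(A_{h+1}B_1\cdots A_{h+1}B_s)=\sum_{\pi\in NC(s)}\ \prod_{V\in\pi}\tau\Big(\prod_{j\in V}A_hB_j\Big).\tag{8}$$
Here $NC(s)$ is the set of non-crossing partitions of $\{1,\dots,s\}$, and inner products are in increasing order of $j$.

The law $\mu_k$ of $A_k$ is the Fuss–Catalan law. It is absolutely continuous, with support $[0,b_k]$ and positive density on $(0,b_k)$ [HM]. If $H(z)=\int(z-y)^{-1}\mu_k(dy)$, then $Q=zH$ satisfies the Fuss–Catalan equation $z(Q-1)=Q^{k+1}$.

Part (a) of the next lemma is an instance of Biane's Markov property for free increments [B]. We include the short derivation.

**Lemma 12.** *There is a Markov chain $(Y_h)_{h\ge1}$ with $Y_h\sim\mu_h$ such that:*

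*(a) $\tau(A_1^{d_1}\cdots A_h^{d_h})=\mathbb E[Y_1^{d_1}\cdots Y_h^{d_h}]$ for all integers $d_i\ge0$;*

*(b) the conditional law of $Y_h$ given $Y_{h+1}=y$ is stochastically increasing in $y$.*

*Proof.* Suppose $Y_1,\dots,Y_h$ have been constructed, and let $k=h+1\ge2$. In (8), take $B_1=B$ to be a sorted word and the other $B_j$ to be empty. Decomposing by the block containing 1 gives, for large $|z|$,
$$\sum_{s\ge0}\tau(BA_{h+1}^s)z^{-s}=\sum_{v\ge0}\tau(BA_h^v)H(z)^v=\mathbb E\,\frac{B(Y)}{1-Y_hH(z)}.\tag{9}$$
For $x\ge0$, the function $z(1-xH(z))$ preserves the upper half-plane and is asymptotic to $z$ at infinity. Its reciprocal is therefore the Cauchy transform of a probability measure. Take this measure as the law of $Y_{h+1}$ given $Y_h=x$. Then (9) proves (a), and in particular $Y_{h+1}\sim\mu_k$.

The algebraic function $H$ extends continuously to $(0,b_k)$ from above, with $\operatorname{Im}H<0$ there. By Stieltjes inversion, the law of $Y_h$ given $Y_{h+1}=y\in(0,b_k)$ is
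$$\frac{x}{y\,|1-xH(y)|^2}\,\mu_h(dx).\tag{10}$$

On the upper half-plane, $\arg z+\arg(Q-1)=(k+1)\arg Q$ with principal arguments, by continuity from infinity. Hence at $z=y$ we have $\arg Q=-\theta$ and $\arg(Q-1)=-(k+1)\theta$, where $0<\theta<\pi/(k+1)$. The law of sines in the triangle $0,1,Q$ gives
$$y=\frac{\sin^{k+1}((k+1)\theta)}{\sin\theta\,\sin^k(k\theta)},\qquad y|H(y)|^2=\frac{\sin\theta\,\sin^{k-2}(k\theta)}{\sin^{k-1}((k+1)\theta)}.$$
Since $t\cot t$ decreases on $(0,\pi)$, the ratio $\sin(a\theta)/\sin((k+1)\theta)$ is strictly increasing in $\theta$ for $0<a<k+1$. So $y|H(y)|^2$ is strictly decreasing in $y$.

For $y<y'$, the quadratic
$$x\longmapsto y|1-xH(y)|^2-y'|1-xH(y')|^2$$
is thus negative at 0 and has positive leading coefficient. It has exactly one positive root. The two densities (10) therefore cross once, and the one for $y'$ is the larger for large $x$. This proves (b). ∎

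*Proof of Proposition 11.* We induct on the largest argument. There is nothing to prove when it is 1. When it is $h+1$, rotate the word into the form on the left of (8).

By Lemma 12(b), conditionally on $Y_h=y$ we can realize $Y_1,\dots,Y_h$ as nondecreasing functions of $y$ and of a vector $U$ of independent uniform variables. The monomial $B_j(Y)$ then becomes a nonnegative function $f_j(y,U)$, nondecreasing in every argument.

Let $m_v=\mathbb EY_h^v$ and $Z=\sum_{\pi\in NC(s)}\prod_{V\in\pi}m_{|V|}$. Sample $\pi$ with probability $Z^{-1}\prod_Vm_{|V|}$. Given $\pi$, assign to its blocks independent values with laws $y^{|V|}\mu_h(dy)/m_{|V|}$. Let $\xi_j$ be the value of the block containing $j$, and take $U$ independent of all this. By the rotational symmetry of $NC(s)$, all the $\xi_j$ have the same law. Now
$$\begin{aligned}\tau(A_{h+1}B_1\cdots A_{h+1}B_s)&\le Z\,\mathbb E\prod_{V\in\pi}\mathbb E_U\prod_{j\in V}f_j(\xi_j,U)\\&\le Z\,\mathbb E\prod_{j=1}^sf_j(\xi_j,U)\\&\le Z\,\mathbb E\prod_{j=1}^sf_j(\xi_1,U).\end{aligned}$$

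The first inequality follows from (8), the induction hypothesis and Lemma 12(a). The second is Harris's inequality in $U$. For the third, fix $U$ and write each $f_j(\cdot,U)$ as an integral of indicators of upper half-lines $I_j$. These half-lines are nested, so
$$\mathbb P(\xi_j\in I_j\text{ for all }j)\le\min_j\mathbb P(\xi_1\in I_j)=\mathbb P\Big(\xi_1\in\bigcap_jI_j\Big).$$

Finally, let $B$ be the sorted rearrangement of $B_1\cdots B_s$. Apply (8) to $(B,1,\dots,1)$ and use Lemma 12(a). This identifies the last line above with $\tau(BA_{h+1}^s)$, which is the value of $\varphi^*$ at the sorted arguments. ∎

## References

[B] P. Biane, Processes with free increments, *Math. Z.* 227 (1998), 143–174.

[BGP] J. Borga, E. Gwynne, M. Park, On the geometry of uniform meandric systems, *Comm. Math. Phys.* 404 (2023), 439–494.

[CKST] N. Curien, G. Kozma, V. Sidoravicius, L. Tournier, Uniqueness of the infinite noodle, *Ann. Inst. Henri Poincaré D* 6 (2019), 221–238.

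[FT] V. Féray, P. Thévenin, Components in meandric systems and the infinite noodle, *Int. Math. Res. Not.* (2023); arXiv:2201.11572.

[H] T. E. Harris, A lower bound for the critical probability in a certain percolation process, *Proc. Cambridge Philos. Soc.* 56 (1960), 13–20.

[HM] U. Haagerup, S. Möller, The law of large numbers for the free multiplicative convolution, in *Operator Algebra and Dynamics*, Springer, 2013.

[Ka] V. Kargin, Cycles in random meander systems, *J. Stat. Phys.* 181 (2020); arXiv:2011.13449.

[KMRS] T. Kemp, K. Mahlburg, A. Rattan, C. Smyth, Enumeration of non-crossing pairings on bit strings, arXiv:0906.2183. Numbering refers to the arXiv version.

[NS] A. Nica, R. Speicher, *Lectures on the Combinatorics of Free Probability*, Cambridge University Press, 2006.

[S] P. D. Seymour, On incomparable collections of sets, *Mathematika* 20 (1973), 208–209.

[SY] P. R. F. Schumacher, C. H. Yan, On the enumeration of non-crossing pairings of well-balanced binary strings, *Ann. Comb.* 17 (2013).

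[W] D. J. Wei, Uniform meandric systems as percolation on planar maps: conjectures and a numerical study, arXiv:2610.03730.
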